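# Complete bounded minimal hypersurfaces in every dimension, and the Calabi–Yau property of Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge3$ we construct complete minimal hypersurfaces properly immersed in the unit ball of $\mathbb R^{m+1}$. Thus Calabi's conjecture that complete minimal hypersurfaces are unbounded fails, for immersions, in every dimension. The main step is an extension of the López–Ros boundary deformation to arbitrary Riemannian metrics. It also shows that, in any Riemannian manifold of dimension at least three, every compact bordered minimal surface is a uniform limit of complete minimal surfaces with the same conformal structure.

## 1. Introduction

### Previous results

In 1965 Calabi [9] conjectured that a complete minimal hypersurface of $\mathbb R^{m+1}$ is unbounded. For $m=2$, Nadirashvili [17] gave an immersed counterexample, and Martín and Morales [15] made such examples proper in convex bodies. Colding and Minicozzi [10] proved the conjecture for embedded surfaces of finite topology.

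For $m\ge3$, the product of Nadirashvili's surface with $\mathbb R^{m-2}$ is bounded in only three directions. Aryan and McWeeney [7] recently constructed complete, improperly embedded minimal hypersurfaces in a slab, and proved unboundedness for embedded hypersurfaces of bounded curvature. With Tinaglia [8] they proved properness in $\mathbb R^4$ for embedded hypersurfaces with bounded curvature and finite second Betti number. To my knowledge, no complete bounded minimal hypersurface of $\mathbb R^{m+1}$ was known for any $m\ge3$.

For surfaces, Alarcón, Drinovec Drnovšek, Forstnerič and López [2], building on [3], proved that every conformal minimal immersion of a compact bordered Riemann surface into flat $\mathbb R^n$ is a uniform limit of complete ones. This is called the *Calabi–Yau property* [5]. It is also known for superminimal surfaces in self-dual Einstein four-manifolds [5, 11], and for surfaces in $\mathbb R^n$ with finite symmetry groups [4]. These proofs rely on holomorphic representations that a general metric does not have.

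### New results

Throughout, $\overline M$ is a compact connected smooth surface with nonempty boundary and a smooth conformal structure, and $M$ is its interior. If it is oriented, we call it a bordered Riemann surface. We abbreviate "conformal minimal immersion" to CMI.

**Theorem A.** *Let $m\ge3$ and let $M$ be a bordered Riemann surface. There is a complete proper minimal immersion of $M\times S^{m-2}$ into the open unit ball of $\mathbb R^{m+1}$. The same holds for every geodesic ball of $\mathbb H^{m+1}$ and every geodesic ball of radius less than $\pi/2$ in $S^{m+1}$.*

**Theorem B.** *Let $(N,g)$ be any smooth Riemannian manifold of dimension $n\ge3$. Every smooth CMI $\overline M\to N$ is a uniform limit of continuous maps $\overline M\to N$ whose restrictions to $M$ are complete CMIs. Neither $M$ nor $N$ need be orientable.*

**Theorem C.** *Let $D$ be a domain in such an $N$, with boundary smooth and strictly convex near a point $p\in\partial D$. Let $M$ be a bordered Riemann surface. There is a continuous map $\overline M\to\overline D$, with image in any prescribed neighbourhood of $p$, that restricts to a complete proper CMI $M\to D$.*

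These results concern immersions. We make no claim about embedded hypersurfaces, or about injectivity on $\partial M$, which is obtained in [2, 11].

### Method

We start from the mechanism in Alarcón's construction of a proper maximal disk [1], which follows Morales [16]. One applies to the Weierstrass data a López–Ros transformation [14], that is, a holomorphic family of complex rotations about a fixed axis. The family is close to the identity on a compact set and large near the boundary. It moves the boundary in a chosen plane, which is taken tangent to a convex hypersurface.

We use rotations about a null axis, with a parameter of size $\sqrt k\,e^{ikz/2}$. This scaling comes from the Riemann–Hilbert method of [2, 3]. In a curved metric the rotated data no longer define a surface. The new point is that a second, small, non-holomorphic complex rotation repairs this, and that the permitted size of the push depends only on the ambient metric. We can then iterate using Nadirashvili's Pythagorean estimate. Theorem A follows from Theorem C by the symmetry reduction of Hsiang and Lawson [13].

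## 2. Preliminaries

Near each boundary circle fix a conformal coordinate $z=x+iy$, with $x\in\mathbb R/2\pi\mathbb Z$, $y\ge0$, and boundary $y=0$. Allowing $y\ge-\eta$ gives a larger surface $\overline M_\eta$. Let $\mathcal M$ be the set of smooth CMIs into $N$ defined on some $\overline M_\eta$, $\eta>0$.

We write $\xi\cdot\xi'$ for the complex bilinear product on $\mathbb C^n$, and $|\cdot|$ for Hermitian and operator norms. A vector is *null* if $\xi\cdot\xi=0$.

### 2.1. Models

A *model* consists of a smooth metric $g$ on $\mathbb R^n$ and a $g$-isometry
$$\gamma(p)=\sigma p+\tau,\qquad \sigma=\operatorname{diag}(1,\dots,1,\pm1).$$
We require that $E=(g_{ij})^{-1/2}$, $E^{-1}$, $DE$ and $D^2E$ be bounded by a constant $K$. Put $\kappa=\sup|DE|$. **The letter $C$ denotes constants depending only on $n$ and $K$.**

The columns of $E$ form an orthonormal frame. For constant vectors $\xi,\xi'$ define $\Gamma$ by $\nabla_{E\xi}(E\xi')=E\,\Gamma(\xi)\xi'$, and extend it complex linearly. Then $\Gamma_p(\xi)\in\mathfrak{so}(n,\mathbb C)$, $|\Gamma_p|\le C\kappa$, and $|\Gamma_p-\Gamma_q|\le C|p-q|$.

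On a horizontal strip in $\mathbb C$, a map $h$ into the model, a vector function $\xi$, or a matrix function $a$ is *equivariant* if, respectively,
$$h(z+2\pi)=\gamma h(z),\qquad \xi(z+2\pi)=\sigma\xi(z),\qquad a(z+2\pi)=\sigma a(z)\sigma .$$
Sobolev norms are taken over one period.

Set $\phi_h=E(h)^{-1}h_z$. The map $h$ is a CMI exactly when $\phi_h$ is null, nowhere zero, and satisfies the harmonic map equation
$$\bar\partial\phi_h+\Gamma_h(\overline{\phi_h})\,\phi_h=0. \tag{1}$$
In that case $h^*g=2|\phi_h|^2|dz|^2$. Solutions of class $W^{2,4}$ are smooth in the interior.

**Lemma 1.** *On a strip $y_1\le y\le\delta$, let $\chi\in W^{1,4}$ be equivariant, null and nowhere zero, and let $w$ be a continuous equivariant map. Suppose that*
$$w_x=2E(w)\operatorname{Re}\chi\ \text{ on } y=\delta,\qquad w_y=-2E(w)\operatorname{Im}\chi\ \text{ on every vertical segment}, \tag{2}$$
*and that $\bar\partial\chi+\Gamma_w(\bar\chi)\chi=0$. Then $w$ is a CMI of class $W^{2,4}$ and $\phi_w=\chi$.*

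*Proof.* Write $2\chi=\alpha-i\beta$ with $\alpha,\beta$ real. The imaginary part of the equation for $\chi$ says that
$$I:=\beta_x-\alpha_y+\Gamma_w(\alpha)\beta-\Gamma_w(\beta)\alpha=0.$$
For any smooth pair $(\chi,w)$ satisfying (2), the defect $d=w_x-E(w)\alpha$ vanishes on $y=\delta$. Since $\nabla$ is torsion free, it satisfies
$$d_y=(DE_w[d])\beta+E(w)I .$$
On one period, approximate $\chi$ in $W^{1,4}$, hence uniformly, by smooth $\chi^j$. Solve (2) for $w^j$ with $w^j(i\delta)=w(i\delta)$. Then $w^j\to w$ uniformly and $I^j\to0$ in $L^4$. Gronwall's inequality gives $d^j\to0$ in $L^4$. Hence $w_z=E(w)\chi$, and the lemma follows from (1). ∎

### 2.2. Admissible directions

Let $u$ be a smooth equivariant CMI on a strip around $\mathbb R$, and put $\phi_0=\phi_u|_{\mathbb R}$. A smooth equivariant null field $v:\mathbb R\to\mathbb C^n$ is *admissible* if there is a smooth equivariant $b:\mathbb R\to\mathbb C^n$ with
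$$b\cdot v=0,\qquad (b\cdot b)(\phi_0\cdot v)=-2. \tag{3}$$

**Lemma 2.** *Every continuous, equivariant, nowhere zero null field is a uniform limit of fields $v$ for which $v$ or $e^{ix}v$ is admissible.*

*Proof.* In the punctured null cone, the condition $\phi_0(x)\cdot v=0$ has real codimension two. A generic smooth approximation therefore has $\phi_0\cdot v\ne0$ everywhere.

The vectors $b\in\{\phi_0,v\}^\perp$ satisfying (3) then form a bundle over the circle, with fibre $\{b\in\mathbb C^{n-2}:b\cdot b=1\}$. For $n\ge4$ the fibre is connected, so there is a section. For $n=3$ we obtain $b$ with $b(x+2\pi)=\pm\sigma b(x)$. If the sign is negative, use the pair $(e^{ix}v,e^{-ix/2}b)$. ∎

### 2.3. A solution operator for $\bar\partial$

Let $0<\delta<1$, let $k\ge1/\delta$ be an even integer, and put
$$\Sigma=\{-1/k\le y\le\delta\},\qquad t(z)=\sqrt{ik}\,e^{ikz/2},\qquad |t|^2=ke^{-ky}.$$
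Let $\zeta^*$ be the reflection of $\zeta$ in the line $y=-1/k$. For bounded $f$ on $\Sigma$ define, on the whole half-plane $y\ge-1/k$,
$$Tf(z)=\frac1\pi\int_\Sigma\Big(\frac1{z-\zeta}-\frac1{z-\zeta^*}\Big)f(\zeta)\,dA(\zeta).$$
The kernel decays quadratically along $\Sigma$. By the standard properties of the Cauchy transform, $Tf$ is continuous, lies in $W^{1,4}_{\rm loc}$ of the open half-plane, and satisfies $\bar\partial Tf=f1_\Sigma$ there. Applied to matrices, $T$ preserves equivariance and skew symmetry.

**Lemma 3.** *Let $v$ be a fixed continuous equivariant field on $\mathbb R$. The following hold uniformly in $z$ and $f$, as $k\to\infty$.*

1. *If $f=0$ for $y>l$, where $l\ge1/k$, then $|Tf|\le Cl\sup|f|$.*
2. *If $|f|\le|t|$, then $|Tf|\le Ck^{-1/2}$.*
3. *If $|f|\le|v(x)||t|^2$, then $|Tf(z)|\le C|v(x)|+o(1)$. Moreover, $Tf=o(1)$ on $y\ge l$ for each fixed $l>0$.*

*Proof.* Let $\mathcal K$ be the kernel and put $s=\operatorname{Im}\zeta+1/k$. Since $|z-\zeta^*|\ge\max(s,|z-\zeta|)$,
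$$|\mathcal K|=\frac{2s}{\pi|z-\zeta||z-\zeta^*|}\le\min\Big(\frac1{|z-\zeta|},\frac s{|z-\zeta|^2}\Big).$$
Use the first bound for $|z-\zeta|\le l$ and the second elsewhere. This gives $\int_{0<s<l}|\mathcal K|\le Cl$, and hence part 1.

Summing over the strips $j/k\le s\le(j+1)/k$ gives $\int|\mathcal K||t|\le Ck^{-1/2}$ and $\int|\mathcal K||t|^2\le C$. The first of these is part 2. For fixed $r>0$,
$$\int_{|z-\zeta|>r}|\mathcal K||t|^2\le\frac Cr\int_0^\infty ske^{-ks}\,ds=\frac C{rk}.$$
Part 3 follows from the uniform continuity of $|v|$, and from the uniform convergence $t\to0$ on $y\ge l/2$. ∎

## 3. The López–Ros deformation in a curved collar

Let $u$ be as in §2.2. Denote by $\mathcal H_\delta$ the set of equivariant CMIs $h$ on $|y|\le\delta$ with
$$\|h-u\|_{C^1}\le\delta,\qquad \|h-u\|_{W^{2,4}}\le1.$$
The gluing argument in §4 requires us to deform all these maps at once.

**Proposition 4.** *There are $\varepsilon_0,C_0>0$, depending only on $n$ and $K$, with the following property. Let $v$ be admissible for $u$, with $|v|\le\varepsilon_0$. Fix a sufficiently small $\delta>0$, depending on $u$ and $v$.*

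*For all large even $k$ and all $h\in\mathcal H_\delta$ there is an equivariant CMI $w=w_k[h]$ on $-1/k<y\le\delta$. The map $h\mapsto w_k[h]$ is continuous from $C^1$ to $C^0$. As $k\to\infty$, the following hold uniformly in $h$.*

*(a) $w-h\to0$ in $C^1(\{l\le y\le\delta\})$ for each $l>0$, and in $W^{2,4}(\{\delta/2\le y\le\delta\})$.*

*(b) Put $\mu=(\phi_h\cdot v)/(\phi_0\cdot v)$. On $0\le y\le\delta$ we have $|w-h|\le C_0|v(x)|+o(1)$ and*
$$\big|w(z)-h(z)-2E(h(x))\operatorname{Re}\big(e^{ikz}\mu(x)v(x)\big)\big|\le C_0\kappa|v(x)|^2+o(1).$$

*(c) $|\phi_w|\ge k|v(x)|/6$ on $0\le y\le1/k$.*

*Proof.* Constants $C_u$ may depend on the model and on $u,v,b$, but not on $\delta,k,h$. We choose $\varepsilon_0$ first, then $\delta$, then $k$. The symbol $o(1)$ refers to $k\to\infty$ with $\delta$ fixed.

Extend $v,b,\phi_0$ independently of $y$. Write $\phi=\phi_h$ and $\Omega=\Gamma_h(\bar\phi)$. Let $|\cdot|_\delta$ denote the supremum on the line $y=\delta$.

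**Step 1: rotation about the axis $v$.** Define a skew matrix $X$ by
$$X\xi=(\xi\cdot v)b-(\xi\cdot b)v .$$
Then $Xv=0$, $X^2\xi=-(b\cdot b)(\xi\cdot v)v$, and $X^3=0$. By (3),
$$\psi:=e^{tX}\phi=\phi+tX\phi+t^2\mu v . \tag{4}$$
This field is null and equivariant.

Since $X^2\phi_0\neq0$ and $X^3=0$, the vectors $\phi_0,X\phi_0,X^2\phi_0$ are linearly independent. Also $|\phi-\phi_0|\le C_u\delta$. For small $\delta$ we therefore have $|\mu-1|\le1/100$ and
$$C_u^{-1}(1+|t|+|t|^2)\le|\psi|\le C_u+3|v||t|^2 . \tag{5}$$
For small $\varepsilon_0$ and $\delta$, it follows that
$$\int_{-1/k}^\delta|\psi|\,dy\le C_u\delta+9\varepsilon_0\le1 . \tag{6}$$

By (1), the error $Y=\bar\partial\psi+\Omega\psi$ equals $\big(\bar\partial(e^{tX})+[\Omega,e^{tX}]\big)\phi$. Since $t$ is holomorphic, $|Y|\le C_u(|t|+|t|^2)$. Since $\psi$ is null and $\Omega$ is skew, $Y\cdot\psi=0$. The skew matrix $Z$ defined by
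$$Z\xi=\frac{(\xi\cdot\bar\psi)Y-(\xi\cdot Y)\bar\psi}{|\psi|^2}$$
thus satisfies $Z\psi=Y$. Using (5), we get
$$\bar\partial\psi+(\Omega-Z)\psi=0,\qquad |Z|\le C_u|t|. \tag{7}$$
For fixed $k$, the functions $\psi,\Omega,Z$ depend continuously in $C^0$ on $h\in C^1$.

**Step 2: closing the period.** For $a\in\mathfrak{so}(n,\mathbb C)$ with $|a|\le1/4$, put
$$A(a)=(1+a)(1-a)^{-1}\in SO(n,\mathbb C).$$
Then $|A(a)^{\pm1}|\le2$.

For $\alpha\in C^0([0,2\pi],\mathbb R^n)$ and $q\in\mathbb R^n$, solve $c'=E(c)\alpha$ with $c(0)=q$, and set $P(\alpha,q)=c(2\pi)-\gamma q$. The map $P$ is $C^1$ and vanishes at $(2\operatorname{Re}\phi_0,u(0))$. Its derivative in $\alpha$ there has the form $\dot\alpha\mapsto\int_0^{2\pi}Q\dot\alpha\,dx$, where $Q(x)$ is a continuous family of invertible real matrices.

The map
$$a\longmapsto4\int_0^{2\pi}Q\operatorname{Re}(a\phi_0)\,dx \tag{8}$$
sends continuous equivariant $\mathfrak{so}(n,\mathbb C)$-valued functions onto $\mathbb R^n$. Indeed, suppose $\ell\neq0$ annihilates its image. At each $x\in(0,2\pi)$, the nonzero real vector $\xi=Q^T\ell$ then satisfies $\operatorname{Re}(\xi\cdot a\phi_0)=0$ for all $a\in\mathfrak{so}(n,\mathbb C)$. This makes $\xi$ a complex multiple of the null vector $\phi_0$, which is impossible.

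The entries of an equivariant matrix are periodic or antiperiodic, so they can be approximated by Laurent polynomials in $e^{ix/2}$ with the same symmetry. Hence there is a real linear family $p_s$, $s\in\mathbb R^n$, of entire equivariant $\mathfrak{so}(n,\mathbb C)$-valued functions on which (8) is an isomorphism.

Apply the implicit function theorem to
$$P\big(2\operatorname{Re}[A(a+p_s(\cdot+i\delta))\chi],\,q\big)=0$$
near $s=0$, $(a,\chi,q,\delta)=(0,\phi_0,u(0),0)$. Here $a$ and $\chi$ range over continuous functions on $[0,2\pi]$. We obtain a unique small solution $s$, Lipschitz in the data on a fixed neighbourhood. Since $h$ is equivariant, $s=0$ for the data $(0,\phi(\cdot+i\delta),h(i\delta),\delta)$.

Now let $a$ be a continuous equivariant skew matrix function on $\Sigma$, with $|a|_\delta\le1/C_u$. Let $s(a)$ be the solution for the data $(a(\cdot+i\delta),\psi(\cdot+i\delta),h(i\delta),\delta)$. It is defined for small $\delta$ and large $k$, and
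$$|s(a)-s(a')|\le C_u|a-a'|_\delta,\qquad |s(0)|\le C_u|\psi-\phi|_\delta=o(1). \tag{9}$$
Put $\hat a=a+p_{s(a)}$. When $|\hat a|\le1/4$, define $w[a]$ by solving (2) with $\chi=A(\hat a)\psi$ and $w(i\delta)=h(i\delta)$. By the choice of $s(a)$, the map $w[a]$ is equivariant.

**Step 3: the correcting rotation.** For a constant $\Lambda\geq1$, give the continuous equivariant skew matrix functions on $\Sigma$ the norm
$$\|a\|=\sup_\Sigma|a|+\Lambda|a|_\delta .$$
Let $\mathcal B$ be the ball $\|a\|\le1/8$.

By (9), we can choose $\Lambda$ of type $C_u$ so that $s$ is defined on $\mathcal B$ and $\sup|p_{s(a)}-p_{s(a')}|\le\Lambda|a-a'|_\delta$. Then $|\hat a|\le1/8+o(1)\le1/4$ on $\mathcal B$.

The horizontal equation in (2) gives $|w[a]-w[a']|_\delta\le C_u|a-a'|_\delta$, with a constant independent of $\Lambda$. Enlarge $\Lambda$ to exceed this constant. Gronwall's inequality on vertical segments, together with (6), now gives
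$$\sup|\hat a-\hat a'|+\sup|w[a]-w[a']|\le C\|a-a'\|. \tag{10}$$
The constant here is independent of $u$. This is the purpose of the weight $\Lambda$.

Define the equivariant skew matrix function
$$\mathcal N(a)=\tfrac12(1+\hat a)(\Omega-Z)(1-\hat a)-\tfrac12(1-\hat a)\,\Gamma_{w[a]}\big(\overline{A(\hat a)\psi}\big)\,(1+\hat a).$$
By (5), (7) and (10), on $\mathcal B$ we have
$$|\mathcal N(a)|\le W,\qquad|\mathcal N(a)-\mathcal N(a')|\le W\|a-a'\|,\qquad W:=C_u(1+|t|)+C|v||t|^2 .$$
By Lemma 3, $|f|\le W$ implies
$$\|Tf\|\le C\varepsilon_0+(1+\Lambda)C_u\delta+o(1).$$
Choose $\varepsilon_0$ in terms of $n,K$, then $\delta$, then $k$, so that this is at most $1/8$. Then $T\mathcal N$ is a contraction of $\mathcal B$. Let $a$ be its fixed point, and put $w=w[a]$ and $A=A(\hat a)$. These depend continuously on $h\in C^1$.

We have $\bar\partial\hat a=\mathcal N(a)$ and $\bar\partial A=2(1-\hat a)^{-1}(\bar\partial\hat a)(1-\hat a)^{-1}$. Therefore
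$$\bar\partial A=A(\Omega-Z)-\Gamma_w(\overline{A\psi})A .$$
By (7), the nowhere zero null field $\chi=A\psi$ satisfies $\bar\partial\chi+\Gamma_w(\bar\chi)\chi=0$. By Lemma 1, $w$ is a CMI and $\phi_w=A\psi$.

On $0\le y\le1/k$ we have $k/e\le|t|^2\le k$. So (4) gives $|\psi|\ge k|v|/3$ there for large $k$. This proves (c).

**Step 4: convergence away from the boundary.** Write $\mathcal N(a)=\mathcal N_0+\mathcal N_1$. Here $\mathcal N_0$ is obtained by replacing $Z$ by $0$ and $\psi$ by $\phi$ in the formula for $\mathcal N$, keeping $\hat a$ and $w$. It vanishes when $\hat a=0$ and $w=h$. Hence
$$|\mathcal N_0|\le C_u\min(1,|\hat a|+|w-h|),\qquad|\mathcal N_1|\le C_u|t|+C\kappa|v||t|^2 .$$
Set
$$\vartheta=\sup_{0<l<\delta}\ \limsup_{k\to\infty}\ \sup_{h\in\mathcal H_\delta}\ \sup_{l\le y\le\delta}|a|\ \le\ 1/8 .$$
For fixed $l>0$, we have $\psi-\phi\to0$ uniformly on $l\le y\le\delta$. Use (9) and compare the equations (2) for $w$ and for $h$. This gives
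$$|\hat a|+|w-h|\le C_u\vartheta+o(1)\qquad\text{on }l\le y\le\delta,$$
with $C_u$ independent of $l$. By Lemma 3(1), $|T\mathcal N_0|\le C_u\delta\vartheta+C_ul+o(1)$ everywhere. Since $l$ is arbitrary,
$$|T\mathcal N_0|\le C_u\delta\vartheta+o(1).$$
By Lemma 3(2) and (3), $T\mathcal N_1\to0$ on every half-plane $y\ge l>0$. Thus $\vartheta\le C_u\delta\vartheta$. Taking $\delta$ small forces $\vartheta=0$.

It follows that $T\mathcal N_0\to0$ uniformly and $s(a)\to0$. Applying Lemma 3 to $\mathcal N_1$ gives
$$|A-1|\le C\kappa|v(x)|+o(1)\quad\text{on }\Sigma. \tag{11}$$
On $l\le y\le\delta$ we have $A\to1$ and $w-h\to0$. Since $w_z=E(w)A\psi$, the latter convergence holds in $C^1$.

Both $T\mathcal N(a)$ and $\bar\partial T\mathcal N(a)=\mathcal N(a)1_\Sigma$ tend to zero uniformly on $\delta/4\le y\le2\delta$. The interior $L^4$ estimate for $\bar\partial$ gives $A\to1$ in $W^{1,4}(\{\delta/2\le y\le\delta\})$. In this space $\psi-\phi\to0$ and $\phi$ is bounded. Hence $w_z-h_z\to0$ in the same space, which proves (a).

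**Step 5: the shape near the boundary.** By (2) and (4),
$$\partial_y(w-h)=-2\operatorname{Im}\big[t^2\mu E(w)Av\big]-2\operatorname{Im}\big[(E(w)A-E(h))\phi+tE(w)AX\phi\big].$$
The absolute value of the second bracket has integral $o(1)$ over $0\le y\le\delta$. Indeed, its first term is bounded and tends to zero on each $y\ge l>0$, while $\int|t|\,dy=O(k^{-1/2})$. Thus
$$(w-h)(z)=2\operatorname{Im}\int_y^\delta t^2\mu E(w)Av\,dy'+o(1). \tag{12}$$
In particular, $|w-h|\le C|v(x)|+o(1)$. With (11), this gives $|E(w)A-E(h)|\le C\kappa|v(x)|+o(1)$. Replacing $E(w)A$ by $E(h)$ in (12) therefore costs at most $C\kappa|v(x)|^2+o(1)$.

The functions $\mu E(h)$ are uniformly Hölder continuous, by the $W^{2,4}$ bound on $h$. Replacing them by their values at $y=0$ costs $o(1)$. Finally, $\int_y^\delta t^2\,dy'=ie^{ikz}+o(1)$. This proves (b). ∎

## 4. Extending the deformation to the whole surface

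### 4.1. The linear theory

Let $u:\overline M'\to N$ be a smooth CMI of a compact connected surface with nonempty boundary. Let $\nu$ be its normal bundle, and let $S_0^2$ be the bundle of trace-free symmetric 2-tensors on $\overline M'$. Put
$$\mathcal X=W^{2,4}(u^*TN),\qquad\mathcal Y=L^4(\nu)\times W^{1,4}(S^2_0).$$
For small $\xi\in\mathcal X$ and $h=\exp_u\xi$, define $F(\xi)\in\mathcal Y$ as follows. Its first component is the mean curvature vector of $h$, parallel transported to $u$ and projected to $\nu$. Its second component is the trace-free part of $h^*g$. Then $F(\xi)$ vanishes on an open set exactly when $h$ is a CMI there.

The first component is affine in $\nabla^2\xi$, with coefficients depending smoothly on the 1-jet of $\xi$. The second depends smoothly on the 1-jet alone. Since $W^{2,4}$ embeds compactly in $C^1$, the map $F$ is smooth and weakly sequentially continuous on a small closed ball.

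**Lemma 5.** *$DF(0)$ has a bounded right inverse $\mathcal R$.*

*Proof.* We have
$$DF(0)\xi=\big(\mathcal J\xi^\perp,\ \mathcal L\xi^\top-2\langle\mathrm{II},\xi^\perp\rangle\big),$$
where $\mathcal J$ is the Jacobi operator and $\mathcal L$ is the trace-free Lie derivative of $u^*g$. The system is triangular, so it suffices to treat these two elliptic operators separately.

Extend the metric, the bundle $\nu$, its connection and the potential of $\mathcal J$ smoothly to the double of $\overline M'$. On this closed connected surface, the formal adjoints have finite-dimensional kernels. No nonzero element of these kernels vanishes on an open set. For $\mathcal J$ this is unique continuation for systems with scalar Laplace principal part [6]. For $\mathcal L$ the elements are locally real parts of holomorphic quadratic differentials.

Extend any given data from $\overline M'$ by a bounded linear extension operator. By unique continuation, we can add a smooth term, supported in a disc outside $\overline M'$ and depending linearly and boundedly on the data, that makes the extension orthogonal to the adjoint kernel. Solve on the closed surface and restrict. ∎

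The inverse function theorem for $F\circ\mathcal R$ gives a map $S$ on a small closed ball of $\mathcal Y$ with
$$F(Sf)=f,\qquad\|Sf\|\le\mathrm{const}\,\|f\|.$$
This map is weakly sequentially continuous. Indeed, $Sf=\mathcal Rf'$, where $f'$ is the unique solution of $F(\mathcal Rf')=f$ in a fixed closed ball, and weak limits of solutions are solutions.

The implicit function theorem also shows that, after a $C^\infty$-small change of $g$ or of the conformal structure, there is a CMI that is $W^{2,4}$-close to $u$. Here we identify the nearby bundles of trace-free tensors by projection.

**Lemma 6.** *(i) Every smooth CMI $\overline M\to N$ is a uniform limit of elements of $\mathcal M$.*

*(ii) If $M$ is a Riemann surface, every nonempty open subset of $N$ contains $u(\overline M)$ for some $u\in\mathcal M$.*

*Proof.* (i) Choose diffeomorphisms $\overline M\to\overline M_\eta$ that tend smoothly to the inclusion as $\eta\to0$. Apply the preceding remark to the pulled-back conformal structures. The resulting CMIs of $\overline M_\eta$ are smooth on $\overline M_{\eta/2}$.

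(ii) Every open Riemann surface immerses holomorphically in $\mathbb C$ [12]. So there is a Euclidean CMI $\overline M_\eta\to\mathbb C\subset\mathbb R^n$. Choose coordinates centred in the given open set, with $g_{ij}(0)=\delta_{ij}$. The metrics $g_{ij}(\lambda\,\cdot)$ tend smoothly to the Euclidean metric on compact sets as $\lambda\to0$. Apply the remark and rescale. ∎

### 4.2. Gluing

A *chart* for $u\in\mathcal M$ along a boundary circle consists of:

- a model and a $\gamma$-invariant open set $U\subset\mathbb R^n$;
- a local isometry $\Pi:U\to N$ with $\Pi\circ\gamma=\Pi$;
- an equivariant lift of $u$ to $U$ near that circle.

We use the same letter for a map and its lift.

**Proposition 7.** *Let $u\in\mathcal M$. Along each boundary circle, choose a chart and an admissible field $v$ with*
$$|v|\le\varepsilon_0,\qquad \operatorname{dist}(u(\mathbb R),\mathbb R^n\setminus U)>C_0\sup|v|.$$
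*Then there are $\delta>0$ and maps $u^k\in\mathcal M$, for large even $k$, with the following properties.*

*(a) $u^k\to u$ in $C^1$ on compact subsets of $M$.*

*(b) On each collar $0\le y\le\delta$,*
$$|u^k-u-V_k|\le C_0\kappa|v(x)|^2+o(1),\qquad V_k(z):=2E(u(x))\operatorname{Re}(e^{ikz}v(x)).$$

*(c) $(u^k)^*g\ge(k|v(x)|/5)^2|dz|^2$ on $0\le y\le1/k$.*

*Proof.* Apply §4.1 on a surface $\overline M'=\overline M_\eta$ where $u$ is defined. Fix $\delta<\eta$ small enough for Proposition 4 on every collar. By the distance assumption and Proposition 4(b), we may also assume that all the maps $w_k[h]$ send $0\le y\le\delta$ into $U$ for large $k$.

Let $\mathcal Y_0\subset\mathcal Y$ be the closed subspace of data vanishing on the collars $-\eta\le y\le\delta$. Let $\mathcal D$ be a closed ball about $0$ in $\mathcal Y_0$. If its radius is small, then for each $f\in\mathcal D$ the map $h_f=\exp_uSf$ lifts on each collar to an element of $\mathcal H_\delta$.

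Let $O$ be the union of the annuli $\delta/2\le y\le\delta$. On $O$ write
$$w_k[h_f]=\exp_u(Sf+d_k(f)).$$
By Proposition 4(a), $d_k(f)\to0$ in $W^{2,4}(O)$, uniformly on $\mathcal D$. For fixed large $k$, the map $d_k$ is weakly sequentially continuous. Indeed, it is bounded, and weak convergence of $f$ implies $C^1$ convergence of $h_f$, hence uniform convergence of $w_k[h_f]$.

Fix a bounded linear extension operator $\mathcal E:W^{2,4}(O)\to\mathcal X$, and set
$$G_k(f)=F(Sf+\mathcal Ed_k(f))\quad\text{on }\overline M\setminus\{y<\delta/2\}.$$
This vanishes on $O$, so its extension by zero belongs to $\mathcal Y_0$. Since $F(Sf)=f$,
$$\sup_{f\in\mathcal D}\|f-G_k(f)\|\to0 .$$
For large $k$, the map $f\mapsto f-G_k(f)$ is therefore a weakly sequentially continuous self-map of $\mathcal D$. The space $\mathcal Y_0$ is separable and reflexive, so $\mathcal D$ is weakly compact and metrizable. The Schauder–Tychonoff theorem gives a fixed point $f_k$. It satisfies $G_k(f_k)=0$ and $\|f_k\|\to0$.

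Define $u^k=w_k[h_{f_k}]$ on the collars $y\le\delta$, and $u^k=\exp_u(Sf_k+\mathcal Ed_k(f_k))$ off the collars $y<\delta/2$. The definitions agree on $O$ and give a CMI on a neighbourhood of $\overline M$. Since $h_{f_k}\to u$ in $C^1$, we have $\mu\to1$ on $y=0$. The three conclusions now follow from Proposition 4. ∎

## 5. Completeness: proof of Theorem B

Fix $p_0\in M$, and put $\operatorname{rad}(u)=\operatorname{dist}_{u^*g}(p_0,\partial M)$.

**Lemma 8.** *Let $u\in\mathcal M$ and $L>0$. There is $\tilde u\in\mathcal M$ with $\operatorname{rad}(\tilde u)>L$. It can be taken arbitrarily close to $u$, both uniformly on $\overline M$ and in $C^1$ on a given compact subset of $M$.*

*Proof.* **Charts.** Along each immersed boundary curve, choose an orthonormal normal frame $e_2,\dots,e_n$ that is $2\pi$-periodic, except that $e_n$ may be antiperiodic. Let $\sigma$ record this sign. Put $\gamma(p)=\sigma p+(2\pi,0,\dots,0)$ and
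$$\Pi(p)=\exp_{u(p_1)}\sum_{i\ge2}p_ie_i(p_1).$$
This is a $\gamma$-invariant local diffeomorphism on a tube about the first axis. Pull back $g$. Outside a smaller tube $U$, interpolate invariantly with the Euclidean metric.

This gives a chart along each boundary circle. Fix collars $0\le y\le y_0$ whose lifts stay a positive distance from $\partial U$. **These charts remain fixed throughout the proof**, and so do $\varepsilon_0$ and $C_0$.

**Induction.** Let $J$ be a large integer and put $\varepsilon=10L/J$. On each boundary circle choose disjoint open arcs $I_1,\dots,I_J$. Starting from $u_0=u$, we construct $u_1,\dots,u_J\in\mathcal M$ such that
$$|u_j-u|^2\le C_1j\varepsilon^2+C_1\varepsilon\,1_{I_1\cup\dots\cup I_j}(x)\quad\text{on the collars}, \tag{13}$$
$$\operatorname{rad}(u_j)>\operatorname{rad}(u_{j-1})+\varepsilon/10 . \tag{14}$$
The constant $C_1$ depends only on the charts. Off the collars, and on the given compact set, $u_j$ will be as $C^1$-close to $u_{j-1}$ as we wish.

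The right side of (13) is at most $C_1(10L+1)\varepsilon$. For large $J$, all the lifts therefore stay well inside $U$, they satisfy $|u_j-u|\le1$, and Proposition 7 applies to them whenever $|v|\le2\varepsilon$. Moreover, $\tilde u=u_J$ proves the lemma.

**Choice of direction.** Suppose $u_{j-1}$ is given, and put $d=u_{j-1}-u$. There is a field $v$, admissible for $u_{j-1}$, with
$$\tfrac23\varepsilon<|v|<2\varepsilon,\qquad|d(x)\cdot E(u_{j-1}(x))v(x)|<\varepsilon^2\quad\text{for }x\notin I_j. \tag{15}$$
To find it, approximate $E(u_{j-1})d$ on the arc complementary to $I_j$ by a nowhere zero real field. Choose a continuous orthonormal pair $v_1,v_2$ perpendicular to that field, and take $\varepsilon(v_1+iv_2)/\sqrt2$. Extend equivariantly across $I_j$, using that the null vectors of norm $\varepsilon$ form a connected set for $n\ge3$. Finally apply Lemma 2. The conditions (15) are unaffected by a factor $e^{ix}$.

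Apply Proposition 7 to $u_{j-1}$ and $v$, and let $u_j$ be the resulting map for a large $k$.

**Displacement.** We have $|V_k|\le C\varepsilon e^{-ky}$ and $d(z)-d(x)=O(y)$. So (15) gives
$$|d\cdot V_k|\le2\varepsilon^2+C\varepsilon1_{I_j}(x)+o(1).$$
By Proposition 7(b), on $0\le y\le\delta$,
$$|u_j-u|^2\le|d|^2+C\varepsilon^2+C\varepsilon1_{I_j}(x)+o(1).$$
On the rest of the collars the same estimate follows from Proposition 7(a). This proves (13) for large $k$.

**Distance.** Choose $l>0$ so small that $p_0$ lies outside the collars $y\le l$, at $u_{j-1}$-distance greater than $\operatorname{rad}(u_{j-1})-\varepsilon/100$ from them. Consider a path from $p_0$ to $\partial M$. By Proposition 7(a), its $u_j$-length before it first reaches $y=l$ is at least $\operatorname{rad}(u_{j-1})-\varepsilon/100-o(1)$. It later crosses a strip $0\le y\le1/k$. By Proposition 7(c), this costs at least $2\varepsilon/15$. This proves (14). ∎

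**Passing to a limit.** We use the following standard argument twice. Suppose we construct $u_j\in\mathcal M$ successively, with $\operatorname{rad}(u_j)>j$, so that they converge uniformly on $\overline M$. Suppose also that each $u_{j+1}$ can be taken arbitrarily $C^1$-close to $u_j$ on any chosen compact subset of $M$.

After constructing $u_j$, choose a compact domain $M_j\subset M$ whose complement has $u_j$-distance greater than $j$ from $p_0$. Arrange that the $M_j$ increase and exhaust $M$. Make the subsequent $C^1$ errors on $M_j$ summable, and so small that the limit $u_\infty$ satisfies
$$u_\infty^*g\ge\tfrac14u_j^*g\quad\text{on }M_j\text{, for every }j.$$
On $M$, the map $u_\infty$ is a $C^1$, conformal, weakly harmonic immersion, hence a smooth CMI. Every divergent path from $p_0$ has length at least $j/2$ for every $j$. So $u_\infty|_M$ is complete.

*Proof of Theorem B.* By Lemma 6(i), we may assume that the given map lies in $\mathcal M$. Apply Lemma 8 with $L=1,2,\dots$. Choose the uniform errors to have arbitrarily small sum, so that in particular all images stay in a compact subset of $N$. Pass to the limit as above. ∎

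## 6. Properness: proof of Theorem C

Strict convexity provides a function $\rho$ near $p$, with $d\rho\ne0$ and positive definite $g$-Hessian, such that locally $D=\{\rho<0\}$. Its composition with a CMI is strictly subharmonic.

Take normal coordinates at $p$. For small $r$, use a cutoff at scale $r$ to interpolate between $g$ on $B_r$ and the Euclidean metric outside $B_{2r}$. With $\gamma=\mathrm{id}$ and $U=B_r$, this gives a chart for every map into $B_r$. Since $g_{ij}(q)-\delta_{ij}=O(|q|^2)$, the bound $K$ is independent of $r$, and $\kappa=O(r)$.

There are constants $0<\lambda_1\le\lambda_2$, independent of small $r$, such that the coordinate Hessian satisfies $2\lambda_1\le D^2\rho\le2\lambda_2$ on $B_r$. The bundle $\ker(d\rho\circ E)$ over $B_r$ is trivial of rank $n-1\ge2$. So there is a smooth null field $v_0$ on $B_r$ with
$$|v_0|=1,\qquad d\rho(Ev_0)=0.$$

**The tangential push.** Let $u\in\mathcal M$ satisfy $u(\overline M)\subset D\cap B_{r/2}$. On $\partial M$ put $G=-\rho\circ u>0$, and suppose that $G^*(u):=\max G$ is small in terms of $r$ and $\varepsilon_0$. Let $c=1/(8\lambda_2)$.

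By Lemma 2, choose an admissible $v$ that closely approximates $\sqrt{cG}\,v_0\circ u$, up to a factor $e^{ix}$. Apply Proposition 7.

On $\partial M$ we have $|V_k|_g^2=2|v|^2$, so $|v|^2\le|V_k|^2\le3|v|^2$ for small $r$. The term $d\rho(V_k)$ is as small as we wish, uniformly in $k$, by the choice of $v$. The error in Proposition 7(b) is $O(r)|v|^2+o(1)$. Fix $r$ small enough, independently of $u$. For a close enough approximation and large $k$, Taylor's formula gives
$$\tfrac12\lambda_1cG\le\rho(u^k)-\rho(u)\le4\lambda_2cG\quad\text{on }\partial M.$$
With $\theta=\lambda_1c/2$, we obtain
$$\tfrac12G\le-\rho(u^k)\le(1-\theta)G\ \text{ on }\partial M,\qquad\sup_{\overline M}|u^k-u|\le C_2\sqrt{G^*(u)} . \tag{16}$$
The constants $\theta$ and $C_2$ are independent of $u$. For small $G^*(u)$ the image of $u^k$ lies in $B_r$, and the maximum principle then gives $u^k(\overline M)\subset D$. Also $u^k\to u$ in $C^1$ on compact subsets of $M$.

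**Iteration.** By Lemma 6(ii), choose $u_0\in\mathcal M$ with image in $D$ and very close to $p$. Obtain $u_{j+1}$ from $u_j$ by one tangential push, followed by Lemma 8 with $L=j+1$. Take the uniform error in Lemma 8 so small that the image stays in $D$ and
$$G^*(u_{j+1})\le(1-\theta/2)G^*(u_j),\qquad\sup|u_{j+1}-u_j|\le2C_2\sqrt{G^*(u_j)} .$$
The total displacement is at most a fixed multiple of $\sqrt{G^*(u_0)}$. If $u_0$ is close enough to $p$, all the images stay in $B_{r/4}$ and in a compact subset of the prescribed neighbourhood. So the induction continues.

Pass to the limit as in §5. We obtain a continuous map $u$ on $\overline M$ that is a complete CMI on $M$, with $\rho\circ u\le0$ on $M$ and $\rho\circ u=0$ on $\partial M$. Strict subharmonicity gives $\rho\circ u<0$ on $M$. Thus $u(M)\subset D$ and $u(\partial M)\subset\partial D$, so $u:M\to D$ is proper. ∎

## 7. Hypersurfaces: proof of Theorem A

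Each ball in Theorem A is a Euclidean ball $B_R\subset\mathbb R^{m+1}$ with a metric $e^{2\omega(|x|)}|dx|^2$. In the flat case, $\omega=0$ and $R=1$. In the hyperbolic and spherical cases, $e^{\omega(s)}=2/(1\mp s^2)$ and $R<1$. In all three cases,
$$1/R+\omega'(R)>0 .$$

For $R'$ slightly larger than $R$, let $N=\{x\in\mathbb R^3:x_3>0,\ |x|<R'\}$, with the metric
$$g=e^{2f}|dx|^2,\qquad2f=(m-2)\log x_3+m\,\omega(|x|).$$
Let $D=N\cap\{|x|<R\}$. Its boundary in $N$ is a hemisphere, whose principal curvatures in the metric $g$ are
$$e^{-f}\Big(\frac1R+\partial_{|x|}f\Big)=\frac m2e^{-f}\Big(\frac1R+\omega'(R)\Big)>0 .$$
Theorem C gives a continuous map $u=(u_1,u_2,u_3):\overline M\to N$ that restricts to a complete CMI $M\to(D,g)$, with $|u|=R$ on $\partial M$. By compactness, $u_3$ is bounded below by a positive constant.

Define the immersion
$$\Phi:M\times S^{m-2}\to\mathbb R^2\times\mathbb R^{m-1},\qquad\Phi(q,\xi)=\big(u_1(q),u_2(q),u_3(q)\xi\big).$$
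Since $|\Phi|=|u|$, it is a proper map into $B_R$.

**Minimality.** Let $\nu$ be the Euclidean unit normal of $u$, and let $H$ be the sum of its Euclidean principal curvatures. Minimality in the metric $g$ means $H-2\partial_\nu f=0$, that is,
$$H-(m-2)\frac{\nu_3}{u_3}-m\,\partial_\nu\omega=0 . \tag{17}$$
The Euclidean principal curvatures of $\Phi$ are the two of $u$, together with $-\nu_3/u_3$ repeated $m-2$ times. So (17) says exactly that $\Phi$ is minimal for $e^{2\omega}|dx|^2$.

**Completeness.** The induced metric is
$$e^{2\omega}\big(u^*|dx|^2+u_3^2\,g_{S^{m-2}}\big).$$
Since $u(\overline M)$ is a compact subset of $N$, this is uniformly equivalent to the complete product metric $u^*g+g_{S^{m-2}}$. Hence $\Phi$ is complete. ∎

When $M$ is the disc and $m\ge4$, these hypersurfaces are simply connected. For $m=3$, passing to the universal cover gives a complete bounded minimal immersion $\mathbb R^3\to\mathbb R^4$.

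## References

1. A. Alarcón, *On the existence of a proper conformal maximal disk in $\mathbb L^3$*, arXiv:math/0609181.
2. A. Alarcón, B. Drinovec Drnovšek, F. Forstnerič, F. J. López, *Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves*, Proc. London Math. Soc. 111 (2015).
3. A. Alarcón, F. Forstnerič, *The Calabi–Yau problem, null curves, and Bryant surfaces*, Math. Ann. 363 (2015).
4. A. Alarcón, F. Forstnerič, *The Calabi–Yau and Sullivan conjectures for minimal surfaces with symmetries*, arXiv:2610.31847.
5. A. Alarcón, F. Forstnerič, F. Lárusson, *Holomorphic Legendrian curves in $\mathbb{CP}^3$ and superminimal surfaces in $\mathbb S^4$*, arXiv:1910.12996.
6. N. Aronszajn, *A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order*, J. Math. Pures Appl. 36 (1957).
7. S. Aryan, A. D. McWeeney, *On the Calabi–Yau conjectures for minimal hypersurfaces in higher dimensions*, arXiv:2602.16048.
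8. S. Aryan, A. D. McWeeney, G. Tinaglia, *Calabi–Yau conjecture for minimal hypersurfaces in $\mathbb R^4$ with bounded geometry*, arXiv:2608.04364.
9. E. Calabi, *Problems in differential geometry*, Proc. U.S.–Japan Seminar in Differential Geometry (Kyoto, 1965), p. 170.
10. T. H. Colding, W. P. Minicozzi II, *The Calabi–Yau conjectures for embedded surfaces*, Ann. of Math. 167 (2008).
11. F. Forstnerič, *The Calabi–Yau property of superminimal surfaces in self-dual Einstein four-manifolds*, arXiv:2004.03536.
12. R. C. Gunning, R. Narasimhan, *Immersion of open Riemann surfaces*, Math. Ann. 174 (1967).
13. W.-Y. Hsiang, H. B. Lawson, *Minimal submanifolds of low cohomogeneity*, J. Differential Geom. 5 (1971).
14. F. J. López, A. Ros, *On embedded complete minimal surfaces of genus zero*, J. Differential Geom. 33 (1991).
15. F. Martín, S. Morales, *Complete proper minimal surfaces in convex bodies of $\mathbb R^3$*, Duke Math. J. 128 (2005).
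16. S. Morales, *On the existence of a proper minimal surface in $\mathbb R^3$ with a conformal type of disk*, Geom. Funct. Anal. 13 (2003).
17. N. Nadirashvili, *Hadamard's and Calabi–Yau's conjectures on negatively curved and minimal surfaces*, Invent. Math. 126 (1996).
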